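\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,vlined,noend]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\pcr}{pcr}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\newcommand{\E}{\mathbf{E}}

\title{A Near-Logarithmic Bound on the Gap Between\\ Crossing Number and Pair-Crossing Number on All Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the gap between the crossing number of a graph, which counts crossing points, and its pair-crossing number, which counts pairs of edges that cross. For a graph with pair-crossing number $k$, the best published bound on the crossing number is $O(k^{3/2})$ in the plane, and the bounds that are independent of the surface are essentially quadratic. We prove the bound $O(k\log k\,(\log\log k)^2)$ on every surface, with an absolute constant. Our algorithm removes curves one at a time and reroutes along each removed curve all curves that cross it. The analysis resembles the scheme of [Dharangutte, Gao, Huang, and Yu, 2025], in which paths of unrestricted length serve as separators and a sum over overlapping pairs is bounded by a logarithm times a linear sum. Where they use shortest paths, we use a uniformly random curve. On average, such a curve creates no more copies of old crossings than the rerouting erases, up to a controlled error, and it splits the neighbors of each curve it meets in a balanced way. Whether the gap is bounded by a constant is left open.
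\end{abstract}

\section{Introduction}

In this paper we compare two ways of counting crossings. The \emph{crossing number} $\crn(G)$ is the least number of crossing points in a drawing of a graph $G$. The \emph{pair-crossing number} $\pcr(G)$ is the least number of pairs of edges that cross. Clearly $\pcr(G)\le \crn(G)$. Pach and T\'oth~\cite{PT00} began the systematic study of these parameters, and bounding $\crn(G)$ in terms of $\pcr(G)$ has been a central problem on crossing numbers ever since (see \cite{Sch} for a survey).

The two parameters look alike, because two edges cross at most once in a drawing that attains $\crn(G)$. Indeed, if two edges cross twice, we can exchange their arcs between the two crossings. However, an exchange makes each edge inherit crossings of the other, so it can increase the number of crossing pairs. Some new pairs must be accepted: a drawing that may use only a prescribed set of crossing pairs can require exponentially many crossings~\cite{KM91}. The task is to remove the repeated crossings while creating few new ones.

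\subsection{Our Results and Technical Overview}

We write $\crn_\Sigma$ and $\pcr_\Sigma$ for the two parameters on a surface $\Sigma$, which may be orientable or not.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every surface $\Sigma$ and every graph $G$ with $k=\pcr_\Sigma(G)\ge 3$,
\[
\crn_\Sigma(G)\le C\,k\ln k\,(\ln\ln k)^2 .
\]
\end{theorem}

Since $\crn_\Sigma(G)\ge k$, this is optimal up to a factor $\log^{1+o(1)}k$. Table~\ref{tab:results} compares it with earlier bounds.

\begin{table}[htbp]
\caption{Upper bounds on the crossing number of a graph with pair-crossing number $k$.}\label{tab:results}
\centering\small
\begin{tabular}{lll}
\toprule
Surface & Bound & Reference\\
\midrule
Plane & $2k^2$ & Pach and T\'oth~\cite{PT00}\\
Plane & $O(k^2/\log k)$, $O(k^2/\log^2k)$ & Valtr~\cite{Val05}, T\'oth~\cite{Tot08}\\
Plane & $O(k^{7/4}\log^{3/2}k)$ & T\'oth~\cite{Tot13}\\
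Plane & $O(k^{3/2}\log^2k)$, $O(k^{3/2}\log k)$ & Matou\v{s}ek~\cite{Mat14}, Karl and T\'oth~\cite{KT21}\\
Plane & $O(k^{3/2})$ & Sol\'e Pi~\cite{SP22}\\
Any & $2k^2$ & Pelsmajer, Schaefer, and \v{S}tefankovi\v{c}~\cite{PSS09}\\
\midrule
\textbf{Any} & $O(k\log k\,(\log\log k)^2)$ & \textbf{Theorem~\ref{thm:main}}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Paths as Separators.}
The planar bounds with exponent below $2$ remove a small separator from the intersection graph of the edges, and then allow each removed edge to cross everything. A different use of separators is due to Dharangutte, Gao, Huang, and Yu~\cite{DGHY25} in their work on balanced districting. They remove shortest paths in sequence, without any bound on their length, and charge a pair of overlapping districts to a removed path that it touches. The resulting quadratic \emph{correlation} sum is at most $O(\log n)$ times the corresponding linear sum.

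We take from this scheme the use of paths of unrestricted length, with pieces of edges, called \emph{strings}, as both the removed paths and the overlapping objects. To \emph{settle} a string $f$, we reroute each of the $d(f)$ strings that cross it along $f$, from its first crossing with $f$ to its last. The rerouted parts cross each other $O(d(f)^2)$ times, however long $f$ is. We show that the strings can be chosen so that the correlation sum $\sum d(f)^2$ is $O(k\log k)$. The lemmas of \cite{DGHY25} do not apply to this setting, and we use two symmetries of a uniformly random $f$.

\paragraph{Two Symmetries.}
First, rerouting along $f$ copies the crossings that earlier steps placed on $f$. Suppose that such a crossing lies on $f$ between two crossings with $g$. Settling $f$ may copy it to $g$, but settling $g$ erases it. The two choices are equally likely, so these effects cancel.

Second, we may cut a rerouted string $g$ into the parts before and after its detour. For a random neighbor $f$, each part keeps about half of the neighbors of $g$ on average, so $f$ acts as a balanced separator for $g$. A neighbor $h$ is duplicated if its crossings with $g$ enclose those of $f$. In that case settling $h$ would have erased the pair $\{f,g\}$.

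\paragraph{The Challenge and the Solution.}
Both cancellations can fail when two crossing strings are rerouted at the same time, because an object cannot be erased twice. We therefore cut a rerouted string only with a small constant probability, which leaves slack in the second cancellation. The error in the first one is then controlled by the number of uncut detours on a string. A weighting argument allows us to cap this number at $O(\log\log k)$, and the cap accounts for the factor $(\log\log k)^2$.

\subsection{Related work}

\paragraph{Crossing Numbers.}
The bounds of \cite{Tot13,Mat14,KT21,SP22} rest on separator theorems for string graphs. The optimal such theorem was stated by Lee~\cite{Lee17}. Davies, Rz\k{a}\.{z}ewski, Spalding-Jamieson, and Walczak~\cite{DRSW26} recently gave a new proof, after a flaw was found in the original one. For simple $n$-vertex graphs in the plane, Kolman and Matou\v{s}ek~\cite{KM04} proved $\crn(G)=O(\log^3 n\,(\pcr(G)+\sum_v\deg(v)^2))$, and Sol\'e Pi~\cite{SP22} reduced the factor to $\log n$. Since $k\le n^4$, Theorem~\ref{thm:main} removes the degree term at the price of a factor $(\log\log n)^2$. The quadratic bounds of \cite{PT00,PSS09} hold even for the odd-crossing number, which we do not treat.

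\paragraph{Techniques.}
Exchanging arcs and redrawing one edge along another are standard operations; see, for example, \cite{Tot13,KT21}. Splitting objects along a randomly chosen input object, and analyzing the splits by which of two objects comes first, goes back to the binary space partitions of Paterson and Yao~\cite{PY90}. The term $d\ln d$ in our potential is the usual one for quicksort. The correlation sums in \cite{DGHY25} come from the rounding method of Chan and Har-Peled~\cite{CH12}. Our proof is self-contained.

\subsection{Open Problems}

We do not prove that $\crn(G)=O(\pcr(G))$, even in the plane. Our argument never uses planarity, which might help to remove the logarithm. A smaller step would be to remove the factor $(\log\log k)^2$. It would also be interesting to obtain a local version, which bounds the number of crossings on each edge when each edge is crossed by few other edges.

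\section{Preliminaries}

Graphs may have parallel edges but no loops. In a \emph{drawing}, edges are piecewise linear curves whose interiors avoid the vertices. There are finitely many crossings, and at each of them exactly two \emph{strands} (short subcurves of edges) cross transversally. We allow an edge to cross itself, and we count such crossings. They can be removed by deleting the closed subcurve, which creates no new crossing.

\paragraph{Configurations.}
The algorithm maintains the following object.

\begin{definition}
A \emph{configuration} is a drawing together with a finite set of subcurves of edges, called \emph{strings}, whose parameter intervals are disjoint. In the interior of each string, finitely many subcurves with disjoint parameter intervals are marked as \emph{gaps}. No string or gap ends at a crossing. The parts of strings outside the gaps are \emph{raw}, and everything else in the drawing is \emph{settled}. We require that the two strands of each crossing are both raw or both settled, and we call the crossing raw or settled accordingly.
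\end{definition}

Let $X$ be the number of settled crossings. Two distinct strings are \emph{neighbors} if they have a raw crossing. For a string $g$, let $\Gamma(g)$ be its set of neighbors, let $d(g)=|\Gamma(g)|$ be its \emph{degree}, and let $n(g)$ be its number of gaps. To \emph{cut} $g$ at a gap is to replace $g$ by the two strings before and after this gap. The gap stays in the drawing as a settled curve that belongs to no string.

\paragraph{Intervals.}
Orient each string arbitrarily. For $f\in\Gamma(g)$, let $I_g(f)$ be the subcurve of $g$ from its first to its last raw crossing with $f$. It may be a single point. Define
\begin{align*}
\alpha_g(f)&=\#\{h\in\Gamma(g): I_g(h)\text{ starts before }I_g(f)\text{ starts}\},\\
\beta_g(f)&=\#\{h\in\Gamma(g): I_g(h)\text{ ends after }I_g(f)\text{ ends}\},\\
\inn_g(f)&=\#\{h\in\Gamma(g)\setminus\{f\}: I_g(h)\subseteq I_g(f)\},\\
\out_g(f)&=\#\{h\in\Gamma(g)\setminus\{f\}: I_g(h)\supseteq I_g(f)\}.
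\end{align*}
The next fact says that a random neighbor is a balanced separator for $g$. We use the convention $0\ln 0=0$.

\begin{fact}\label{fact:split}
Fix a string $g$ of degree $d\ge1$, and let all sums range over $f\in\Gamma(g)$. Each of $\alpha=\alpha_g(f)$ and $\beta=\beta_g(f)$ takes every value in $\{0,\dots,d-1\}$ exactly once. Moreover:
\begin{enumerate}
\item[(a)] $\sum\inn_g(f)=\sum\out_g(f)=:\nu\le d^2/2$;
\item[(b)] $\sum(\alpha+\beta-d)=-d$;
\item[(c)] $\sum\min(\alpha,\beta)\ge d(d-2)/4$;
\item[(d)] $\sum(\alpha\ln\alpha+\beta\ln\beta-d\ln d)\le-(d^2-1)/2$.
\end{enumerate}
\end{fact}

\begin{proof}
Intervals of different neighbors have different endpoints. This gives the first claim and (b). Both sums in (a) count the nested pairs of intervals. For each integer $t\ge1$, at least $d-2t$ neighbors have $\min(\alpha,\beta)\ge t$, and summing over $t\le d/2$ gives (c). Finally, (d) follows from
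\[
2\sum_{i<d}i\ln i\le 2\int_1^d x\ln x\,dx=d^2\ln d-\frac{d^2-1}{2}.\qedhere
\]
\end{proof}

\section{An Algorithm for Redrawing}\label{sec:algorithm}

In this section we prove the following theorem. Applying it to a drawing that attains $\pcr_\Sigma(G)$ gives Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:redraw}
Given a drawing on any surface with no self-crossings and with $k\ge3$ crossing pairs of edges, Algorithm~\ref{alg:redraw} terminates, with the following guarantees:
\begin{enumerate}
\item[(1)] If $d_i$ is the degree of the $i$-th chosen string at the time it is chosen, then $\sum_i d_i^2=O(k\log k)$.
\item[(2)] The output is a drawing of the same graph with $O(k\log k\,(\log\log k)^2)$ crossings.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

Section~\ref{sec:potential} defines the potential, and Section~\ref{sec:settle} describes the algorithm. We bound the average effect of one step on the settled crossings in Section~\ref{sec:crossings}, and on the potential in Section~\ref{sec:correlation}. Section~\ref{sec:together} combines the two bounds.

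\subsection{The Potential}\label{sec:potential}

We fix the parameters
\[
L=1+\ln(6k),\qquad \theta=\frac1{39},\qquad r=1+\frac{\theta}{8},\qquad N=2\lceil\log_r(33L)\rceil=O(\log\log k).
\]
No string will have more than $N$ gaps. The \emph{weight} of a string with $n$ gaps is $w(n)=1+33\,r^{\,n-N}$. This function is increasing, and
\begin{equation}\label{eq:weights}
w(N)=34,\qquad w(N/2)\le 1+\frac1L\le 2,\qquad w(n+1)-w(n)=\frac{\theta}{8}\bigl(w(n)-1\bigr).
\end{equation}
The potential of a configuration is
\[
\Phi=\sum_g\phi(d(g),n(g)),\qquad\text{where}\quad \phi(d,n)=d\,w(n)+\frac{d\ln d}{L}.
\]
On integer arguments, $\phi$ is nonnegative and nondecreasing in each argument. Since $(j+1)\ln(j+1)-j\ln j\le 1+\ln(j+1)$, the price of one more neighbor is
\begin{equation}\label{eq:marginal}
\phi(j+1,n)-\phi(j,n)\le w(n)+1\qquad\text{whenever } j+1\le 6k.
\end{equation}
The algorithm will maintain $\Phi\le 6k$. In that case every string $g$ satisfies
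\begin{equation}\label{eq:degree}
d(g)\le\tfrac12\sum_h d(h)\le \tfrac12\Phi\le 3k.
\end{equation}

A string with exactly $N$ gaps is \emph{full}, and its \emph{middle gap} is the $(N/2)$-th one. There are at most $N/2$ gaps on either side of the middle gap.

\begin{definition}\label{def:tidy}
A configuration is \emph{admissible} if every string has at most $N$ gaps and $\Phi\le 6k$. An admissible configuration is \emph{tidy} if:
\begin{enumerate}
\item[(T1)] no string crosses itself;
\item[(T2)] any two gaps cross at most once;
\item[(T3)] for each full string $g$, the middle gap lies in $I_g(f)$ for at least $d(g)/2$ neighbors $f$.
\end{enumerate}
\end{definition}

These properties are obtained by deleting closed subcurves, exchanging arcs, and cutting at middle gaps. The proof is in Appendix~\ref{app:tidy}.

\begin{lemma}\label{lem:tidy}
An admissible configuration can be made tidy without increasing $X$, $\Phi$, or the number of raw crossings.
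\end{lemma}

\subsection{Settling a String}\label{sec:settle}

Let $f$ be a string of positive degree in a tidy configuration. The operation $\textsc{Settle}(f)$ has two stages.

\paragraph{Rerouting.}
By (T1), $f$ is a simple arc. Hence, on any surface, there is a thin rectangle $R=[0,1]\times[-1,1]$ whose center line $[0,1]\times\{0\}$ is a subarc of $f$ containing all crossings of $f$. We choose $R$ so that the rest of the drawing meets it in vertical segments, one for each crossing of $f$, and so that these segments contain no end of a string or gap.

Consider a neighbor $g\in\Gamma(f)$. Let $x_g$ be the point where $g$ enters $R$ just before its first raw crossing with $f$. Let $y_g$ be the point where $g$ leaves $R$ just after its last one. We erase the part of $g$ between $x_g$ and $y_g$. This part is $I_g(f)$ together with two short raw arcs that have no further crossings.

We then join $x_g$ to $y_g$ by a \emph{detour} inside $R$. The detour goes vertically to a height $\lambda_g\in(0,1)$, then horizontally, and then vertically to $y_g$. The heights $\lambda_g$ are distinct. If $I_g(f)$ is a single point, the detour is the original vertical segment. All neighbors of $f$ are rerouted simultaneously.

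\paragraph{Cutting.}
We remove $f$ from the set of strings, so all of it becomes settled. The detour of each neighbor $g$ becomes a new gap of $g$. If $g$ was full before the operation, we cut it at the new gap. Otherwise we cut it there with probability $\theta$.

\medskip
The result is a configuration, because all new crossings lie in $R$ and no raw strand remains in $R$. Every string has at most $N$ gaps. The number of raw crossings has strictly decreased. We denote the changes in $X$ and $\Phi$ by $\Delta_fX$ and $\Delta_f\Phi$. Only $\Delta_f\Phi$ depends on the random cuts.

\begin{algorithm}[htbp]
\caption{Redrawing with few crossings}\label{alg:redraw}
\KwIn{A drawing with no self-crossings and $k$ crossing pairs of edges.}
Make every edge a string with no gaps\;
\While{there is a raw crossing}{
Make the configuration tidy, using Lemma~\ref{lem:tidy}\;
Choose a string $f$ with $d(f)\ge1$ and an outcome of $\textsc{Settle}(f)$ such that $\Delta_fX/N^2+d(f)^2+312L\cdot\Delta_f\Phi\le0$\;
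Apply this outcome\;
}
\Return the drawing\;
\end{algorithm}

We show by averaging that the required choice exists. In the next two subsections we fix a tidy configuration, let $f$ range over its strings of positive degree, and put
\[
Q=\sum_f d(f)^2.
\]

\subsection{Bounding the Settled Crossings}\label{sec:crossings}

\begin{lemma}\label{lem:crossings}
$\sum_f\Delta_fX\le N^2Q$.
\end{lemma}

\begin{proof}
In $\textsc{Settle}(f)$, each detour crosses $f$ at most twice, and two detours cross at most four times. This accounts for at most $2d(f)+4\binom{d(f)}2=2d(f)^2$ crossings. Every other new crossing is between the horizontal part of a detour and a settled strand that crosses $f$ at some point $p$. We call it a \emph{copy} of $p$. The detour of $g$ can create a copy of $p$ only if $p$ lies on $f$ between two raw crossings with $g$, that is, only if $p\in I_f(g)$.

Fix a settled crossing $p$ with strands $a$ and $b$. If $a$ lies on a string $g$, we call $g$ the \emph{owner} of $a$ and put
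\[
S_a=\{f\in\Gamma(g): a\text{ lies in }I_g(f)\}.
\]
If $a$ lies on no string, put $S_a=\emptyset$. Define $S_b$ in the same way. By (T1), no string owns both strands.

If $f\in S_a\cup S_b$, then $\textsc{Settle}(f)$ erases a strand of $p$. The crossing $p$ disappears and has no copies. For any other $f$, the crossing $p$ survives. It has at most $|S_a|$ copies if $f$ owns $a$, at most $|S_b|$ copies if $f$ owns $b$, and none otherwise. Thus the contribution of $p$ and its copies to $\sum_f\Delta_fX$ is at most
\[
|S_a|+|S_b|-|S_a\cup S_b|=|S_a\cap S_b|.
\]

It remains to sum this error over $p$. If $f\in S_a\cap S_b$, then both strands of $p$ lie in gaps of neighbors of $f$. There are at most $Nd(f)$ such gaps. By (T1) and (T2), they have at most $N^2d(f)^2/2$ crossings among themselves. Therefore $\sum_p|S_a\cap S_b|\le N^2Q/2$. Since $N\ge2$, we conclude that
\[
\sum_f\Delta_fX\le 2Q+\frac{N^2}{2}Q\le N^2Q.\qedhere
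\]
\end{proof}

\subsection{Bounding the Correlation Sum}\label{sec:correlation}

We now show that the potential pays for the sum of squared degrees.

\begin{lemma}\label{lem:potential}
$\sum_f\E[\Delta_f\Phi]\le-Q/(156L)$.
\end{lemma}

We first split $\Delta_f\Phi$ into terms that each depend on a single rerouted string. Fix an outcome of $\textsc{Settle}(f)$. Each old string $g\ne f$ has two \emph{children} if it is cut, and one child otherwise. A string outside $\Gamma(f)$ is its own child. For a child $g'$ of $g$, let $C(g')$ be the set of old neighbors of $g$ that had, before the operation, a raw crossing with the part of $g$ retained in $g'$. There are three possibilities.
\begin{itemize}
\item If $g\notin\Gamma(f)$, then $|C(g')|=d(g)$ and $n(g')=n(g)$.
\item If $g\in\Gamma(f)$ is not cut, then $|C(g')|=d(g)-1-\inn_g(f)$ and $n(g')\le n(g)+1$.
\item If $g\in\Gamma(f)$ is cut, then the sets $C(\cdot)$ of its two children have sizes $\alpha_g(f)$ and $\beta_g(f)$, and they share exactly $\out_g(f)$ strings. The two children have at most $n(g)$ gaps in total.
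\end{itemize}
For $g\in\Gamma(f)$, define
\begin{equation}\label{eq:cost}
c_g(f)=\sum_{g'\text{ child of }g}\phi\bigl(|C(g')|,n(g')\bigr)-\phi\bigl(d(g),n(g)\bigr)+38\out_g(f)\cdot\mathbf 1[g\text{ is cut}].
\end{equation}
The last term pays for the increase in the degrees of other strings.

\begin{lemma}\label{lem:decouple}
For every outcome of $\textsc{Settle}(f)$, we have $\Delta_f\Phi\le\sum_{g\in\Gamma(f)}c_g(f)$.
\end{lemma}

\begin{proof}
For an old string $h\ne f$, let $e_h$ be the number of cut strings $g$ such that $h$ belongs to the sets $C(\cdot)$ of both children of $g$. Then
\[
e_h\le d(h)\qquad\text{and}\qquad \sum_he_h=\sum_{g\text{ cut}}\out_g(f).
\]
No raw crossing is created. So a child $h'$ of $h$ and a child $g'$ of $g$ can be neighbors only if $g\in C(h')$ and $h\in C(g')$. In particular, the two children of one string are not neighbors, by (T1). It follows that $d(h')\le|C(h')|+e_h$, and the right side is at most $2d(h)\le6k$ by \eqref{eq:degree}. By \eqref{eq:marginal},
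\[
\phi\bigl(d(h'),n(h')\bigr)\le\phi\bigl(|C(h')|,n(h')\bigr)+e_h\bigl(w(n(h'))+1\bigr).
\]
Every child has weight at most $34$. If $h$ has two children, one of them has at most $N/2$ gaps and hence weight at most $2$. So the terms involving $e_h$ add up to at most $(35+3)e_h=38e_h$. We sum over $h$, and note that removing $f$ only decreases the potential.
\end{proof}

\begin{lemma}\label{lem:onestring}
Every string $g$ of degree $d\ge1$ satisfies $\sum_{f\in\Gamma(g)}\E[c_g(f)]\le-\theta d^2/(4L)$.
\end{lemma}

\begin{proof}
Let $n=n(g)$. We use the notation of Fact~\ref{fact:split}, and all sums range over $f\in\Gamma(g)$ unless stated otherwise.

\paragraph{Case 1: $n<N$.}
Write $w=w(n)$ and $v=w-1$. If $g$ is not cut, the term $d\ln d$ does not increase. By \eqref{eq:weights},
\[
c_g(f)\le\bigl(d-1-\inn_g(f)\bigr)w(n+1)-dw\le\frac{\theta v}{8}\,d-\inn_g(f).
\]
The costs of the uncut outcomes therefore add up to at most
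\begin{equation}\label{eq:uncut}
\frac{\theta v}{8}\,d^2-\nu.
\end{equation}

If $g$ is cut, both children have weight at most $w$, and one has weight at most $w(\lfloor n/2\rfloor)$. Put $\delta=w-w(\lfloor n/2\rfloor)$. Then $0\le\delta\le w$, and $\delta\ge v-1/L$ by \eqref{eq:weights}. We have
\[
c_g(f)\le w(\alpha+\beta-d)-\delta\min(\alpha,\beta)+\frac{\alpha\ln\alpha+\beta\ln\beta-d\ln d}{L}+38\out_g(f).
\]
By Fact~\ref{fact:split}, the costs of the cut outcomes add up to at most
\begin{equation}\label{eq:cut}
-wd-\frac{\delta d(d-2)}{4}-\frac{d^2-1}{2L}+38\nu
\;\le\;38\nu-\frac{\delta d^2}{4}-\frac{d^2}{2L}
\;\le\;38\nu-\frac{vd^2}{4}-\frac{d^2}{4L}.
\end{equation}
The first inequality uses $wd\ge\delta d/2+1/(2L)$.

We multiply \eqref{eq:uncut} by $1-\theta$ and \eqref{eq:cut} by $\theta$, and add. The terms in $\nu$ cancel, because $38\theta=1-\theta$. The coefficient of $vd^2$ is $(1-\theta)\theta/8-\theta/4<0$. The total is thus at most $-\theta d^2/(4L)$.

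\paragraph{Case 2: $n=N$.}
Now $g$ is always cut. Let $S$ be the set of neighbors $f$ for which $I_g(f)$ contains the middle gap. By (T3), $|S|\ge d/2$. We bound
\[
M(f)=\sum_{g'\text{ child of }g}|C(g')|\,w(n(g')).
\]
For every $f$, one child has weight at most $2$, and its set $C(\cdot)$ has size at least $\out_g(f)$. Hence
\[
M(f)\le34(\alpha+\beta)-32\out_g(f).
\]
For $f\in S$, the middle gap is erased, so both children have weight at most $2$. Since $\beta\ge\out_g(f)$, we then have
\[
M(f)\le2(\alpha+\beta)\le34(\alpha+\beta)-32\out_g(f)-32\alpha.
\]
The values $\alpha_g(f)$ are distinct nonnegative integers, so
\[
\sum_{f\in S}\alpha_g(f)\ge\binom{|S|}{2}\ge\frac{d^2}{8}-\frac d4.
\]
The logarithmic terms in \eqref{eq:cost} have a nonpositive sum, by Fact~\ref{fact:split}(d). Using parts (a) and (b) of that fact, we obtain
\[
\sum c_g(f)\le-34d+(38-32)\nu-32\Bigl(\frac{d^2}{8}-\frac d4\Bigr)\le-34d+3d^2-4d^2+8d\le-d^2,
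\]
which is stronger than required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
The neighbor relation is symmetric. By Lemmas~\ref{lem:decouple} and~\ref{lem:onestring},
\[
\sum_f\E[\Delta_f\Phi]\le\sum_g\sum_{f\in\Gamma(g)}\E[c_g(f)]\le-\frac{\theta}{4L}\,Q=-\frac{Q}{156L}.\qedhere
\]
\end{proof}

\subsection{Combining the Bounds: Proof of Theorem~\ref{thm:redraw}}\label{sec:together}

Initially all crossings are raw, so $X=0$. The degrees sum to $2k$, and each is at most $k$. Hence $\Phi\le2k(w(0)+1)\le6k$. We claim that the algorithm maintains
\begin{equation}\label{eq:invariant}
\frac{X}{N^2}+\sum_i d_i^2+312L\cdot\Phi\le312L\cdot6k,
\end{equation}
where the sum is over the strings chosen so far.

Suppose that \eqref{eq:invariant} holds at the start of an iteration. Then $\Phi\le6k$, so the configuration is admissible. Lemma~\ref{lem:tidy} makes it tidy and preserves \eqref{eq:invariant}. If this removes the last raw crossing, we stop at once. Otherwise some string has positive degree, and Lemmas~\ref{lem:crossings} and~\ref{lem:potential} give
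\[
\sum_f\E\Bigl[\frac{\Delta_fX}{N^2}+d(f)^2+312L\cdot\Delta_f\Phi\Bigr]\le Q+Q-2Q=0.
\]
So some string and some outcome satisfy the condition in Algorithm~\ref{alg:redraw}, and applying that outcome preserves \eqref{eq:invariant}.

Each iteration decreases the number of raw crossings, so the algorithm terminates. At that point all crossings are settled. By \eqref{eq:invariant}, we have $\sum_id_i^2\le1872\,kL$, and the number of crossings is
\[
X\le1872\,kLN^2=O\bigl(k\log k\,(\log\log k)^2\bigr).
\]
Every operation keeps each edge a curve between its original endpoints. This proves Theorem~\ref{thm:redraw}, and with it Theorem~\ref{thm:main}.\qed

\paragraph{Remarks.}
All operations take place in an arbitrarily small neighborhood of the crossed edges, away from the vertices. The new drawing therefore keeps the vertex positions and the cyclic order of the edges at each vertex, and uncrossed edges remain uncrossed. The bound does not depend on the number of crossing points in the input drawing.

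\appendix

\section{Omitted Proofs from Section~\ref{sec:algorithm}}\label{app:tidy}

\begin{proof}[Proof of Lemma~\ref{lem:tidy}]
As long as a condition of Definition~\ref{def:tidy} fails, we repair the first one that does.

\paragraph{(T1) fails.}
We delete the closed subcurve between the two visits of the string to a self-crossing. If the two strands lie in different gaps, the remaining parts of these gaps merge into one gap. No crossing is created, and no degree or gap count increases.

\paragraph{(T2) fails.}
Two gaps cross at points $p$ and $q$, and both are simple arcs by (T1). We exchange their subarcs between $p$ and $q$, reversing directions if necessary. The new curves only touch at $p$ and $q$, so we can separate them there. They have the same endpoints as the old gaps and take their places. Thus $X$ decreases by two. The raw parts and the gap counts are unchanged, and so is $\Phi$.

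\paragraph{(T3) fails.}
Let $g$ be a full string of degree $d$ whose middle gap lies in $\sigma<d/2$ of the intervals $I_g(f)$. We cut $g$ at this gap, which does not change the drawing. The two new strings have weight at most $2$. Their degrees $d_1,d_2\le d$ satisfy $d_1+d_2=d+\sigma$. By \eqref{eq:degree},
\[
\frac{d_1\ln d_1+d_2\ln d_2-d\ln d}{L}\le\frac{\sigma\ln d}{L}\le\sigma.
\]
Exactly $\sigma$ other strings gain one neighbor each, at a price of at most $35$ each by \eqref{eq:marginal}. The change in $\Phi$ is therefore at most
\[
2(d+\sigma)-34d+\sigma+35\sigma=38\sigma-32d<0.
\]

\medskip
None of the three repairs increases $X$, $\Phi$, or the number of raw crossings, and each preserves admissibility. Each decreases the total number of crossings plus the total number of gaps. Hence the process ends in a tidy configuration.
\end{proof}

\end{document}
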